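\documentclass[11pt,a4paper]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bracket}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\sign}{sign}

\title{Entropic optimal transport in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

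\begin{abstract}
We show that a product of $\ell$ nonnegative matrices can be scaled to prescribed marginals, without forming the product, by a mirror descent whose linear rate $1-1/\ell$ does not depend on the entries. As a consequence, entropic optimal transport on $N$ points can be solved to accuracy $\delta$ in time $N^{1+o(1)}$, even when the regularization $\eps$ and $\delta$ are quasi-polynomially small. This holds in every fixed dimension for nondegenerate analytic costs on grids or on samples of bounded densities, and in the plane for the quadratic cost on arbitrary point sets.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Sinkhorn algorithm~\cite{sinkhorn,cuturi} is the standard solver for the entropic optimal transport problem
\begin{equation}\label{eq:eot}
\min_{\pi\in\Pi(\mu,\nu)}\ \sum_{x,y}c(x,y)\,\pi(x,y)+\eps H(\pi|\mu\otimes\nu),
\end{equation}
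in which $\Pi(\mu,\nu)$ is the set of couplings of $\mu$ and $\nu$, and $H$ is the relative entropy. Suppose that $\mu$ and $\nu$ are supported on $N$ points of $\R^d$. The input then consists of $O(N)$ numbers. So does the output, because the minimizer has the form $\pi^*=e^{\phi(y)-\psi(x)-c(x,y)/\eps}$. Yet a Sinkhorn step takes $N^2$ operations, and more steps are needed as $\eps$ decreases. L\'eger~\cite{leger} recognized the algorithm as a mirror descent and deduced that for the quadratic cost the marginal error after $n$ steps is $O(1/(n\eps))$. Behind this estimate and its successors lies a question about the problem itself: when $\eps$ is small, must one pay either $N^2$ or a power of $1/\eps$ to solve~\eqref{eq:eot}?

We show that in the main low-dimensional settings one pays neither. Allow $1/\eps$ and $1/\delta$ to be as large as $\exp((\ln N)^{O(1)})$. We compute potentials whose plan $\pi$ satisfies
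\[
H(\pi^*|\pi)\le\delta\qquad\text{in time}\qquad N^{1+o(1)}
\]
in each of the following cases, the dimension being fixed (Theorem~\ref{thm:eot}).
\begin{enumerate}[(i)]
\item The cost is analytic, the points are arbitrary and $\eps\ge N^{-1/d}$.
\item The cost is analytic with $\det D^2_{xy}c\neq0$, the points lie on a grid or are sampled from bounded densities, and $\eps$ is arbitrary.
\item The cost is quadratic, the points are arbitrary in the plane, and $\eps$ is arbitrary.
\end{enumerate}
No regularity is asked of the weights $\mu$ and $\nu$. For the quadratic cost on arbitrary points in dimension $d\ge3$ we obtain a subquadratic bound, equal to $N^{4/3+o(1)}$ for $d=3,4$.

These results come from a general statement on matrix scaling. Let $R=A_1\cdots A_\ell$ be a product of nonnegative matrices with $m$ nonzero entries altogether. We describe a mirror descent whose steps are network flow problems of size $m$, and whose couplings $\pi_n\in\Pi(\mu,\nu)$ approach the minimizer $\pi^*$ of $H(\cdot|R)$ at the rate
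\[
H(\pi_n|\pi^*)\le\Big(1-\frac1\ell\Big)^{n-1}\ell\ln m.
\]
As in~\cite{leger}, the rate is due to the data processing inequality, and it is unaffected by small or zero entries. It follows that $R$ can be scaled in time $\ell\,m^{1+o(1)}$ (Theorem~\ref{thm:product}). For small $\ell$ this is almost the cost of a single Sinkhorn step performed through the factors. We then approximate the kernels of~\eqref{eq:eot} by sparse nonnegative products. In case (i) one approximation suffices. In cases (ii) and (iii) it is adapted to the current potentials, and scaling it removes a quarter of the remaining error.

Earlier bounds are of two kinds. Those of the first kind are polynomial in $1/\eps$. They include the sublinear rates for Sinkhorn in~\cite{awr,dgk,leger,ghosalnutz}, the linear rates of~\cite{cdv}, and the box-constrained Newton methods of~\cite{cmtv,alow}, whose number of steps grows with the range of the potentials. The Nystr\"om method of~\cite{abrn} is nearly linear in $N$ but has a factor $\eps^{-O(d)}$ and a power of $1/\delta$. Convolutions~\cite{solomon} and positive features~\cite{scetboncuturi} make each Sinkhorn step cheaper without reducing the number of steps. The logarithmic iteration count of~\cite{he} requires a large part of the matrix $c/\eps$ to be bounded. Bounds of the second kind are insensitive to $\eps$ but read the whole matrix. The best is due to Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva~\cite{ckl}, who scale an explicit matrix in time almost linear in its number of nonzero entries. For~\eqref{eq:eot} this gives $N^{2+o(1)}$, and we know of no better published bound that is uniform in $\eps$.

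Several of our tools are borrowed. The algorithm of~\cite{ckl} is our subroutine; it was applied to unregularized transport on grids, through a layered graph, in~\cite{jacobsphillips}. Our mirror descent is an instance of the concave--convex procedure for Bethe entropies~\cite{yuille}, and its analysis is that of relative strong convexity~\cite{lfn}. Case (i) uses a subtraction-free version of the butterfly algorithm~\cite{cdy}. Case (ii) combines a multiscale search, as in~\cite{schmitzer}, with Minty's change of variables, as in~\cite{mpw,cpt}. Case (iii) uses random sampling and triangulations as in~\cite{clarkson,aesw}. Repeatedly solving a coarse version of the residual problem is the principle of cost scaling~\cite{gabowtarjan}.

\section{Background}

\subsection{Relative entropy}
All measures in this paper have finite support. For nonnegative vectors $a$ and $b$ we set $H(a|b)=\sum_ia_i\ln(a_i/b_i)$. Terms with $a_i=0$ vanish, and $H(a|b)=\infty$ if $a_i>0=b_i$ for some $i$. We need three classical facts, see~\cite{csiszar}.

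\begin{prop}\label{prop:entropy}
\leavevmode
\begin{enumerate}[(i)]
\item (Data processing.) $H(a|b)$ does not increase when $a$ and $b$ are both summed over the blocks of a partition of the indices.
\item (Pinsker.) If $a$ and $b$ have the same mass $s$, then $\norm{a-b}_1^2\le2sH(a|b)$.
\item (Csisz\'ar.) Let $\mathcal C$ be a compact convex set of nonnegative vectors of equal mass, on which $H(\cdot|b)$ is not identically infinite. Then $H(\cdot|b)$ has a unique minimizer $a^*$ in $\mathcal C$, and $H(a|b)\ge H(a|a^*)+H(a^*|b)$ for all $a\in\mathcal C$.
\end{enumerate}
\end{prop}

\subsection{Matrix scaling}
Let $\mu$ and $\nu$ be positive probability vectors on finite sets $X$ and $Y$. For a nonnegative matrix $R$ on $X\times Y$ put
\[
H^*(R)=\min_{\pi\in\Pi(\mu,\nu)}H(\pi|R),
\]
and let $\pi^*$ be the minimizer when this value is finite. For $R=e^{-c/\eps}$ it is the solution of~\eqref{eq:eot}. Potentials $\phi\colon Y\to\R$ and $\psi\colon X\to\R$ define a plan $\pi(x,y)=e^{\phi(y)-\psi(x)}R(x,y)$, which we do not normalize. If $Z$ is its mass, then
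\begin{equation}\label{eq:gap}
H^*(R)-\bracket{\phi,\nu}+\bracket{\psi,\mu}=H^*(\pi)=H(\pi^*|\pi)\ge-\ln Z.
\end{equation}
When $R$ is positive, $\pi^*$ is itself the plan of a pair of potentials~\cite{sinkhorn}.

\begin{definition}
The pair $(\phi,\psi)$ is \emph{admissible} for $R$ if $Z\le1$. It is a \emph{$\delta$-solution} if moreover $H(\pi^*|\pi)\le\delta$.
\end{definition}

By~\eqref{eq:gap}, a $\delta$-solution gives $H^*(R)$ to within $\delta$. Since $H(\pi^*|\pi)=H(\pi^*|\pi/Z)-\ln Z$, it also satisfies $\norm{\pi-\pi^*}_1\le\sqrt{2\delta}+\delta$, and the same bound holds for its marginal errors.

\subsection{Flow algorithms}\label{sec:flows}
Our running times refer to a size parameter, which is $m$ here and in Section~\ref{sec:product}, and $N$ in Section~\ref{sec:eot}. A rational number is \emph{short} if it is written with $(\ln m)^{O(1)}$ bits, respectively $(\ln N)^{O(1)}$ bits. \emph{We assume throughout that numerical inputs are short, and that the entries of $\mu$ and $\nu$ have a short common denominator.} The $o(1)$ terms depend on the exponent in this assumption. Algorithms are randomized and succeed with high probability.

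A \emph{layered graph} has disjoint vertex sets $V_0=X,V_1,\dots,V_\ell=Y$, and each arc $e$ goes from a vertex $e^-\in V_{k-1}$ to a vertex $e^+\in V_k$ for some $k$. The vertices of $V_1,\dots,V_{\ell-1}$ are called \emph{inner}. A \emph{flow} is a nonnegative function $f$ on the arcs, with outflow $\mu$ on $X$ and inflow $\nu$ on $Y$, whose inflow and outflow agree at each inner vertex $v$. We write $\rho(f)_v$ for their common value and $\cF$ for the set of flows. A flow has mass $1$ on each of the $\ell$ layers of arcs, and $\rho(f)$ has mass $1$ on each inner layer.

\begin{theorem}[\cite{ckl}]\label{thm:flow}
Consider a layered graph with at most $m$ vertices and arcs, with $\cF\ne\emptyset$, and with short arc costs $w_e$. Each of the following can be computed in time $m^{1+o(1)}$.
\begin{enumerate}[(i)]
\item For a short $\zeta>0$, a flow that minimizes $\sum_ef_e(w_e+\ln f_e)$ over $\cF$ to within $\zeta$.
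\item For integer costs, a function $u$ on the vertices, with short values, such that $u(e^+)-u(e^-)\le w_e$ for all $e$ and $\bracket{u,\nu}-\bracket{u,\mu}=\min_{f\in\cF}\bracket{w,f}$.
\end{enumerate}
\end{theorem}

Part (i) is a case of~\cite[Theorem 10.16]{ckl}. For part (ii) one computes a minimum-cost flow by~\cite[Theorem 1.1]{ckl}, and takes for $u$ the shortest-path distances in its residual graph from an auxiliary source~\cite{ckl,bnw}.

\section{Scaling a product by gradient descent}\label{sec:product}

\subsection{Definitions and notations}
Let $R=A_1\cdots A_\ell$, where $A_k$ is a nonnegative matrix on $V_{k-1}\times V_k$, and assume $H^*(R)<\infty$. The nonzero entries of the factors are the arcs of a layered graph. We write $A_e$ for the entry of the arc $e$, and give a path $\omega$ from $X$ to $Y$ the weight $\Gamma(\omega)=\prod_{e\in\omega}A_e$. Then $R(x,y)$ is the total weight of the paths from $x$ to $y$.

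A flow $f$ defines a Markov chain that starts from $\mu$ and chooses each outgoing arc with probability proportional to $f$. Its law on paths is
\[
\gamma_f(\omega)=\prod_{e\in\omega}f_e\Big/\prod_{v\in\omega\text{ inner}}\rho(f)_v,
\]
with $0/0=0$. It uses the arc $e$ with probability $f_e$, and the law $\pi_f$ of its endpoints belongs to $\Pi(\mu,\nu)$. Our objective function is
\[
P(f)=H(\gamma_f|\Gamma)=H(f|A)-\sum_{v\text{ inner}}\rho(f)_v\ln\rho(f)_v.
\]

\begin{lemma}\label{lemma:markov}
We have $H(\pi_f|R)\le P(f)$ for all $f\in\cF$, and $\min_\cF P=H^*(R)$.
\end{lemma}
\begin{proof}
The first claim is data processing. For the second, let $\gamma^*(\omega)=\pi^*(x,y)\Gamma(\omega)/R(x,y)$ for paths $\omega$ from $x$ to $y$, so that $H(\gamma^*|\Gamma)=H^*(R)$. Let $f_e$ be the probability that $\gamma^*$ uses $e$. Then $f\in\cF$ and $\gamma^*\ll\gamma_f$. The function $\ln(\gamma_f/\Gamma)$ is a sum of functions of single arcs, so it has the same mean under $\gamma^*$ and $\gamma_f$. Hence $H^*(R)=H(\gamma^*|\gamma_f)+P(f)\ge P(f)$.
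\end{proof}

Theorem~\ref{thm:flow} does not apply to $P$ because of the concave vertex terms, so we linearize them. Given $\sigma\ge0$ on the inner vertices, extend it by $\sigma=1$ on $X$, put $(A\sigma)_e=A_e\sigma_{e^-}$, and define
\[
T(\sigma)=\argmin_{f\in\cF}H(f|A\sigma).
\]
Let $\rho_0$ be the uniform probability on each inner layer. The iteration we study is
\begin{equation}\label{eq:iteration}
f_{n+1}=T(\rho_n),\qquad\rho_{n+1}=\rho(f_{n+1}).
\end{equation}

\subsection{Main results}

\begin{theorem}[Linear rate]\label{thm:rate}
The iteration~\eqref{eq:iteration} is well defined, and for all $n\ge1$ the coupling $\pi_n=\pi_{f_n}$ satisfies
\[
H(\pi_n|\pi^*)\le H(\pi_n|R)-H^*(R)\le\Big(1-\frac1\ell\Big)^{n-1}\sum_{k=1}^{\ell-1}\ln\abs{V_k}.
\]
\end{theorem}

The iteration tolerates inexact steps, and potentials can be recovered from it. This gives the following algorithmic result.

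\begin{theorem}[Scaling a product]\label{thm:product}
Suppose that the graph of $R=A_1\cdots A_\ell$ has at most $m$ vertices and arcs, that the numbers $\ln A_e$ are short, and that $H^*(R)<\infty$. For any short $\delta\in(0,1)$, a $\delta$-solution for $R$ can be computed in time $\ell\,m^{1+o(1)}$.
\end{theorem}

Both theorems rest on two lemmas. The first compares entropy on vertices with entropy on arcs.

\begin{lemma}\label{lemma:dataprocessing}
If $f,g\in\cF$ and $H(f|g)<\infty$, then $H(\rho(f)|\rho(g))\le(1-1/\ell)\,H(f|g)$.
\end{lemma}
\begin{proof}
Let $a_k$ be the part of $H(f|g)$ coming from the arcs between $V_{k-1}$ and $V_k$, and let $b_k$ be the part of $H(\rho(f)|\rho(g))$ coming from $V_k$. Data processing gives both $b_k\le a_k$ and $b_k\le a_{k+1}$. Therefore
\[
b_k\le\Big(1-\frac k\ell\Big)a_k+\frac k\ell\,a_{k+1},\qquad1\le k\le\ell-1.
\]
In the sum of these inequalities every $a_k$ has coefficient $1-1/\ell$.
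\end{proof}

The second lemma analyzes one step. We state it for a smoothed objective, which will take care of vertices with very little mass. For $\eta\ge0$ let
\[
P_\eta(f)=H(f|A)-\sum_{v\text{ inner}}(\rho(f)_v+\eta)\ln(\rho(f)_v+\eta).
\]
Fix a minimizer $f^\eta$ of $P_\eta$ on $\cF$, and put $\rho^\eta=\rho(f^\eta)$ and $\Delta(\rho)=H(\rho^\eta+\eta\,|\,\rho+\eta)$.

\begin{lemma}\label{lemma:step}
Let $\rho$ be a probability on each inner layer, with $\Delta(\rho)<\infty$. Then $f^+=T(\rho+\eta)$ is well defined, and
\begin{gather}
P_\eta(f^+)-P_\eta(f^\eta)+H(f^\eta|f^+)\le\Delta(\rho),\label{eq:step}\\
\Delta(\rho(f^+))\le(1-1/\ell)\,\Delta(\rho).\label{eq:contraction}
\end{gather}
Moreover $\Delta(\rho_0)\le\sum_{k=1}^{\ell-1}\ln\abs{V_k}$.
\end{lemma}
\begin{proof}
Up to an additive constant, $H(f|A(\rho+\eta))$ is equal to
\[
Q(f)=P_\eta(f)+H(\rho(f)+\eta\,|\,\rho+\eta).
\]
Since $Q(f^\eta)=P_\eta(f^\eta)+\Delta(\rho)$ is finite, Proposition~\ref{prop:entropy}(iii) shows that $f^+$ exists and that $Q(f^\eta)\ge Q(f^+)+H(f^\eta|f^+)$. As $Q\ge P_\eta$, this gives~\eqref{eq:step}.

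Data processing gives $\Delta(\rho')\le H(\rho^\eta|\rho')$ for every $\rho'$. The choice $\rho'=\rho_0$ proves the last claim. The choice $\rho'=\rho(f^+)$ and Lemma~\ref{lemma:dataprocessing} give $\Delta(\rho(f^+))\le(1-1/\ell)H(f^\eta|f^+)$. Finally $H(f^\eta|f^+)\le\Delta(\rho)$ by~\eqref{eq:step} and the minimality of $f^\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Take $\eta=0$. By induction the iterates exist and $\Delta(\rho_n)\le(1-1/\ell)^n\Delta(\rho_0)$. Lemma~\ref{lemma:markov} and~\eqref{eq:step} give
\[
H(\pi_n|R)-H^*(R)\le P(f_n)-\min_\cF P\le\Delta(\rho_{n-1}).
\]
The remaining inequality is Proposition~\ref{prop:entropy}(iii) on $\Pi(\mu,\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Note that $\ell\le m$, and take $\eta=\delta/(6m^2)$.

\emph{Step 1: approximating $f^\eta$.} Put $\zeta=\eta^5/(200\ell^2)$. Starting from $\rho_0$, we compute a flow $f_{n+1}$ with
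\[
\norm{f_{n+1}-T(\rho_n+\eta)}_1\le\zeta,
\]
and set $\rho_{n+1}=\rho(f_{n+1})$. One call to Theorem~\ref{thm:flow}(i), with the costs $-\ln(A(\rho_n+\eta))_e$ rounded to short precision, is enough for this. Indeed, by Proposition~\ref{prop:entropy}(ii) and (iii), a flow whose value is within $\zeta^2/(2\ell)$ of the minimum is within $\zeta$ of the minimizer.

On nonnegative vectors $\Delta$ is $(2/\eta)$-Lipschitz for $\norm{\cdot}_1$. Hence~\eqref{eq:contraction} gives $\Delta(\rho_{n+1})\le(1-1/\ell)\Delta(\rho_n)+2\zeta/\eta$, and so
\[
\Delta(\rho_n)\le e^{-n/\ell}\,\ell\ln m+\frac{\eta^4}{100\ell}.
\]
For some $n=O(\ell\ln(m/\delta))$ the right-hand side is at most $\eta^4/(32\ell)$. Then~\eqref{eq:step} and Pinsker's inequality yield
\begin{equation}\label{eq:flowerror}
\norm{f_{n+1}-f^\eta}_1\le\zeta+\sqrt{2\ell\Delta(\rho_n)}\le\eta^2/2.
\end{equation}

\emph{Step 2: a linear problem with value almost $H^*(R)$.} Let $\sigma=\rho^\eta+\eta$, extended by $1$ on $X$, and let $p_e=f^\eta_e/\sigma_{e^-}$. The sum of $p$ over the first layer of arcs is $1$, and its sum over the arcs leaving an inner vertex is at most $1$. Inequality~\eqref{eq:step} with $\rho=\rho^\eta$ shows that $f^\eta=T(\sigma)$. By Proposition~\ref{prop:entropy}(iii), every $g\in\cF$ satisfies $H(g|f^\eta)<\infty$ and
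\begin{equation}\label{eq:linear}
\sum_eg_e\ln\frac{p_e}{A_e}=H(g|A\sigma)-H(g|f^\eta)\ge H(f^\eta|A\sigma)\ge H^*(R)-m\eta.
\end{equation}
For the last inequality we used $H(f^\eta|A\sigma)=P(f^\eta)-\sum_v\rho^\eta_v\ln(1+\eta/\rho^\eta_v)$ and Lemma~\ref{lemma:markov}.

\emph{Step 3: the potentials.} By~\eqref{eq:flowerror}, the ratios formed from $f_{n+1}$ in place of $f^\eta$ differ from $p_e$ by at most $\eta$. Adding $2\eta$ to them gives numbers $\bar p_e\in[p_e+\eta,p_e+3\eta]$. Compute $w_e\in\eta\mathbb Z$ with
\[
\ln(\bar p_e/A_e)\le w_e\le\ln(\bar p_e/A_e)+2\eta.
\]
Theorem~\ref{thm:flow}(ii), applied to $w/\eta$, provides $u$ such that $u(e^+)-u(e^-)\le w_e$ and, by~\eqref{eq:linear},
\[
\bracket{u,\nu}-\bracket{u,\mu}\ge H^*(R)-m\eta.
\]
Summing over paths, from the last arc to the first, we find
\[
\sum_{x,y}e^{u(y)-u(x)}R(x,y)\le e^{2\ell\eta}\sum_\omega\prod_{e\in\omega}\bar p_e\le e^{2\ell\eta}(1+3m\eta)^\ell\le e^{5m^2\eta}.
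\]
Thus $\phi=u|_Y$ and $\psi=u|_X+5m^2\eta$ are admissible. By~\eqref{eq:gap} their error is at most $6m^2\eta=\delta$. We made $O(\ell\ln(m/\delta))$ calls to Theorem~\ref{thm:flow}.
\end{proof}

\subsubsection*{Discussion on the descent structure}
At a positive flow $g$, the Bregman divergence of the objective is $P(f|g)=H(f|g)-H(\rho(f)|\rho(g))$. It follows that $T(\rho(g))$ minimizes
\[
P(g)+\bracket{P'(g),f-g}+H(f|g),
\]
so~\eqref{eq:iteration} is a mirror descent for the entropy on arcs. Lemma~\ref{lemma:dataprocessing} says that
\[
\tfrac1\ell H(f|g)\le P(f|g)\le H(f|g).
\]
In~\cite{leger} data processing provides an upper bound of this type, which leads to a sublinear rate. Here it provides the lower bound, and the rate is linear.

\begin{example}[Factored kernels]
A matrix of size $N\times N$ given by a nonnegative factorization of rank $k$, as in~\cite{scetboncuturi}, is scaled in time $(Nk)^{1+o(1)}$. On the hypercube $\{0,1\}^d$ with the Hamming cost, $e^{-c/\eps}$ is a product of $d$ matrices with two nonzero entries per row. Entropic transport on its $N=2^d$ points therefore takes time $N^{1+o(1)}$. The Schr\"odinger system of a Markov chain with $s$ transitions, run for $\ell$ steps, is solved in time $\ell(\ell s)^{1+o(1)}$ with no assumption on mixing.
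\end{example}

\section{Entropic optimal transport}\label{sec:eot}

\subsection{Definitions and notations}
We fix the dimension $d$ and a cost $c$ that is real analytic near $[0,1]^d\times[0,1]^d$. Implied constants may depend on both. We assume that the Taylor coefficients of $c$ of order $k$ at a rational point can be computed to $b$ bits in time polynomial in $k$, $b$ and the bit length of the point.

Denote the cross-difference of the cost by
\[
\kappa(x,y;x',y')=c(x,y)-c(x,y')-c(x',y)+c(x',y').
\]
By analyticity there are $h_0,M>0$ with the following property. For $x',y,y'\in[0,1]^d$, the function $\kappa$ is holomorphic in $x\in\C^d$ for $\abs{x-x'}_\infty\le h_0$, and there
\begin{equation}\label{eq:cross}
\abs{\kappa(x,y;x',y')}\le M\abs{x-x'}_\infty\abs{y-y'}_\infty.
\end{equation}

Let $X,Y\subset[0,1)^d$ have at most $N$ points each, and let $\eps,\delta\in(0,1)$. As agreed in Section~\ref{sec:flows}, the coordinates, $\eps$ and $\delta$ are short. We may assume that $N$ is large. We set
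\[
R=e^{-c/\eps},\qquad L=\lceil\log_2(100N^2/\delta)\rceil,\qquad\tau=2^{-L}.
\]

\subsection{Main result}

\begin{theorem}\label{thm:eot}
A $\delta$-solution for $R=e^{-c/\eps}$ can be computed in the following time.
\begin{enumerate}[(i)]
\item $(N+\eps^{-d})^{1+o(1)}$, with no further assumption.
\item $\Lambda^2N^{1+o(1)}$, if $\det D^2_{xy}c\ne0$ on $[0,1]^{2d}$ and every cube of side $N^{-1/d}$ contains at most $\Lambda$ points of $X$ and at most $\Lambda$ points of $Y$.
\item $N^{\alpha_d+o(1)}$ with $\alpha_d=2-\frac2{\lceil d/2\rceil+1}$, if $c(x,y)=\frac12\abs{x-y}^2$. In particular the time is $N^{1+o(1)}$ for $d\le2$.
\end{enumerate}
\end{theorem}

The proof reduces each case to Theorem~\ref{thm:product}. The usual low-rank expansions have terms of both signs, so we begin by replacing them with positive ones.

\subsection{Positive expansions}

\begin{lemma}\label{lemma:positive}
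For each $k$ there is a constant $C$ with the following property. Let $\cB$ be the set of polynomials $2\pm\xi^a$ in $k$ variables, where $a$ is a multi-index with $\abs a\le CL$. Let $E$ be holomorphic on $\{\xi\in\C^k:\abs\xi_\infty\le2\}$ and real at real points, with $\abs{E-1}\le2^{-k-3}$. Then there are coefficients $\lambda_p\ge0$ such that
\[
E\le\sum_{p\in\cB}\lambda_p\,p\le(1+\tau)E\qquad\text{on }[-1,1]^k.
\]
They have $O(L)$ bits and are computed in time $L^{O(1)}$ from approximate Taylor coefficients of $E$.
\end{lemma}
\begin{proof}
Write $E=\sum_ae_a\xi^a$. Cauchy's estimates give $\abs{e_a}\le2^{-k-3-\abs a}$ for $a\ne0$, so $\sum_{a\ne0}\abs{e_a}\le1/8$. Truncate the series at degree $CL$ and round the coefficients to $O(L)$ bits, obtaining $\tilde e_a$ with $\sum_a\abs{e_a-\tilde e_a}\le\tau/8$. On $[-1,1]^k$ the polynomial $\tau/8+\sum_a\tilde e_a\xi^a$ lies between $E$ and $E+\tau/4\le(1+\tau)E$. It can be written as
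\[
\sum_{a\ne0}\abs{\tilde e_a}\big(2+\sign(\tilde e_a)\,\xi^a\big)+\Big(\tilde e_0+\frac\tau8-2\sum_{a\ne0}\abs{\tilde e_a}\Big).
\]
The last term is at least $e_0-1/2>0$, and the constant $1=2-\xi^0$ belongs to $\cB$.
\end{proof}

Elements of $\cB$ take values in $[1,3]$ on $[-1,1]^k$. Since no cancellation occurs, the lemma can be applied repeatedly and the relative errors simply multiply.

\begin{proof}[Proof of Theorem~\ref{thm:eot}(i)]
Fix a large integer $\beta\ge\max(8,2/h_0)$, and let $\ell\ge2$ be the least integer with $\beta^{1-\ell}\le\eps$. For $1\le k\le\ell-1$, a \emph{pair of level $k$} consists of $\beta$-adic cubes $I,J\subset[0,1)^d$ of sides $\beta^{-k}$ and $\beta^{k-\ell}$. Each level has $\beta^{\ell d}=O(\eps^{-d})$ pairs. Let $x_I,y_J$ be the centers, put $\xi_I(x)=\beta^k(x-x_I)$, and define
\[
\Phi_{I,J,p}(x)=\mathbf 1_I(x)\,p(\xi_I(x))\,e^{-c(x,y_J)/\eps},\qquad p\in\cB.
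\]

Let $(I,J)$ have level $k$ and let $y$ be any point of $J$. Let $q$ be either the constant $1$ or, if $k\ge2$, a function $p\circ\xi_{I'}$ with $p\in\cB$ and $I'$ the parent of $I$. We claim that $\mathbf 1_I\,q\,e^{-c(\cdot,y)/\eps}$ is approximated from above, within a factor $1+\tau$, by a nonnegative combination of the functions $\Phi_{I,J,p'}$, $p'\in\cB$.

Indeed, on $I$ this function is a positive constant times $E(\xi_I(x))\,e^{-c(x,y_J)/\eps}$, where
\[
E(\xi)=\frac{q(x)}{q(x_I)}\,e^{-\kappa(x,y;x_I,y_J)/\eps},\qquad x=x_I+\beta^{-k}\xi.
\]
For complex $\xi$ with $\abs\xi_\infty\le2$, the exponent has modulus at most $2M\beta^{-\ell}/\eps\le2M/\beta$ by~\eqref{eq:cross}. The point $\xi_{I'}(x)$ stays within $2/\beta$ of $\xi_{I'}(x_I)$, hence in the polydisc of radius $3/4$. There all monomials have uniformly bounded gradients. Since $q(x_I)\ge1$, we get $E=1+O(1/\beta)$, uniformly in $p$ and $L$. For a large enough constant $\beta$ the claim follows from Lemma~\ref{lemma:positive}.

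The claim with $q=1$ expands each column $R(\cdot,y)$ in functions of level $1$. Next, take a function $\Phi_{I',J',p}$ of level $k-1$. The claim with $y=y_{J'}$, applied on each child $I$ of $I'$ with $J$ the parent of $J'$, expands it in functions of level $k$. Each of these expansions has $L^{O(1)}$ terms. Finally, only $L^{O(1)}$ functions of level $\ell-1$ are nonzero at a given $x\in X$.

Altogether we have a product $\widetilde R$ of $\ell$ nonnegative matrices with $(N+\eps^{-d})\,\ell L^{O(1)}$ nonzero entries, whose logarithms are $O(L+1/\eps)$. After rounding these logarithms upward to short numbers, $R\le\widetilde R\le e^{2\ell\tau}R$. Potentials admissible for $\widetilde R$ are admissible for $R$, and $H^*(R)\le H^*(\widetilde R)+2\ell\tau$. Since $\ell=O(1+\ln(1/\eps))$ we have $2\ell\tau\le\delta/2$. So a $\delta/2$-solution for $\widetilde R$, given by Theorem~\ref{thm:product}, is a $\delta$-solution for $R$.
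\end{proof}

\subsection{Models of the current plan}
For smaller $\eps$ we no longer approximate every entry accurately. The next lemma shows that the small entries of the current plan may be overestimated by a large factor, at the price of a few more iterations.

\begin{lemma}\label{lemma:outer}
Let $(\phi,\psi)$ be admissible for $R$, with plan $\pi$. Let $K$ satisfy
\begin{equation}\label{eq:model}
\pi\le K\le\pi+3\tau\,\pi^{1/4}
\end{equation}
entry by entry, and let $(\phi',\psi')$ be a $\tau$-solution for $K$. Then $(\phi+\phi',\psi+\psi')$ is admissible for $R$, and its plan $\pi'$ satisfies
\[
H(\pi^*|\pi')\le\tfrac34H(\pi^*|\pi)+4\tau N^2.
\]
\end{lemma}
\begin{proof}
Admissibility follows from $\pi'=e^{\phi'-\psi'}\pi\le e^{\phi'-\psi'}K$. Write $\pi^*=e^{\phi^*-\psi^*}\pi$, so that $H(\pi^*|\pi)=\bracket{\phi^*,\nu}-\bracket{\psi^*,\mu}$. By~\eqref{eq:model} and H\"older's inequality,
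\[
\sum e^{(\phi^*-\psi^*)/4}K\le\sum(\pi^*)^{1/4}\pi^{3/4}+3\tau\sum(\pi^*)^{1/4}\le1+3\tau N^2.
\]
Apply~\eqref{eq:gap} to $K$ and the potentials $(\phi^*/4,\psi^*/4)$. This gives
\[
H^*(K)\ge\tfrac14H(\pi^*|\pi)-3\tau N^2.
\]
To conclude, note that $H(\pi^*|\pi)-H(\pi^*|\pi')=\bracket{\phi',\nu}-\bracket{\psi',\mu}\ge H^*(K)-\tau$.
\end{proof}

To construct $K$, write $\pi=e^{-r}$ with
\[
r(x,y)=c(x,y)/\eps-\phi(y)+\psi(x).
\]
Admissibility implies $r\ge0$. Apart from their values being short, this is all we use about the potentials.

\begin{definition}
A rectangle $I\times J\subset X\times Y$ has \emph{size} $\abs I+\abs J$. It is \emph{far} if there are functions $a,b$ such that on it
\[
\max(2L,\,r(x,y)/2)\le a(x)+b(y)\le r(x,y).
\]
It is \emph{smooth} if on it
\[
r(x,y)=a(x)+b(y)+g_y(\xi(x)),
\]
where $\xi\colon I\to[-\frac12,\frac12]^k$ with $k\le d+2$, and each $g_y$ is holomorphic on the unit polydisc, real at real points, and bounded by $5L$. A \emph{good partition} is a partition of $X\times Y$ into far and smooth rectangles. Its size is the sum of their sizes.
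\end{definition}

We require these data to be explicit: $a$ and $b$ are bounded by a short number, and $a$, $b$, $\xi$ and the Taylor coefficients of $g_y$ of order $O(L)$ can be computed to short precision in time $(\ln N)^{O(1)}$. This will be clear from the formulas below. A single entry is a smooth rectangle with $g=0$.

\begin{lemma}\label{lemma:model}
From a good partition of size $S$ one can compute, in time $S(\ln N)^{O(1)}$, a product $K=A_1A_2$ that satisfies~\eqref{eq:model}. The factors are nonnegative and have $SL^{O(1)}$ nonzero entries, whose logarithms are short.
\end{lemma}
\begin{proof}
On a far rectangle take $K=e^{-a(x)}e^{-b(y)}$. Then
\[
e^{-r}\le K\le e^{-L}e^{-(a+b)/2}\le\tau e^{-r/4}.
\]

On a smooth rectangle, cut $[-\frac12,\frac12]^k$ into cubes of side $1/(CL)$ and consider one of them, with center $z$. The gradient of $g_y$ is $O(L)$ on the polydisc of radius $3/4$. So for a large constant $C$, Lemma~\ref{lemma:positive} applies to $E(\xi)=\exp\big(g_y(z)-g_y(z+\xi/(CL))\big)$ and yields coefficients $\lambda_p(y)$. For the rows $x$ with $\xi(x)$ in this cube, take
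\[
K(x,y)=\sum_{p\in\cB}\Big[e^{-a(x)}\,p\big(CL(\xi(x)-z)\big)\Big]\Big[\lambda_p(y)\,e^{-b(y)-g_y(z)}\Big].
\]
Then $e^{-r}\le K\le(1+\tau)e^{-r}$.

Since $r\ge0$, in both cases $\pi\le K\le\pi+\tau\pi^{1/4}$. On each rectangle $K$ is a sum of $L^{O(1)}$ nonnegative matrices of rank one. Each of these gives a column of $A_1$ and a row of $A_2$. Rounding the logarithms of the entries upward multiplies $K$ by at most $1+\tau$, which leaves~\eqref{eq:model} valid.
\end{proof}

\subsection{Good partitions}
In case (ii) the partition is dyadic. It is small because the set where $r$ is small lies close to a $d$-dimensional surface in $\R^{2d}$.

\begin{lemma}\label{lemma:dyadic}
Under the assumptions of Theorem~\ref{thm:eot}(ii), and for short potentials with $r\ge0$, a good partition of size $\Lambda^2N^{1+o(1)}$ can be computed in time $\Lambda^2N^{1+o(1)}$.
\end{lemma}
\begin{proof}
Decrease $h_0$ to a power of $2$ so small that on each dyadic cube of side $h_0$ in $[0,1)^{2d}$,
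\begin{equation}\label{eq:hessian}
\abs{\bracket{u,(D^2_{xy}c+B)v}}\le\tfrac12\abs u\,\abs{Bv}\qquad\text{for all }u,v\in\R^d,
\end{equation}
where $-B$ is the value of $D^2_{xy}c$ at the center. This is possible because $D^2_{xy}c$ is uniformly continuous and has a bounded inverse.

We process these cubes recursively, discarding those that miss $X\times Y$. A cube of side $h$ and center $(x_0,y_0)$ meets $X\times Y$ in a rectangle $I\times J$. On it
\[
r(x,y)=a(x)+b(y)+\kappa(x,y;x_0,y_0)/\eps,
\]
with $a(x)=c(x,y_0)/\eps+\psi(x)$ and $b(y)=(c(x_0,y)-c(x_0,y_0))/\eps-\phi(y)$. By~\eqref{eq:cross} the last term is at most $\theta=Mh^2/\eps$ in absolute value. We apply the first of the following rules that fits.
\begin{enumerate}[(a)]
\item If $h\le N^{-1/d}$, split $I\times J$ into at most $\Lambda^2$ single entries.
\item If $\theta\le L$, keep $I\times J$. It is smooth by~\eqref{eq:cross}, with $\xi(x)=(x-x_0)/h$ and $g_y(\xi)=\kappa(x_0+h\xi,y;x_0,y_0)/\eps$.
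\item Compute $\min_Ia+\min_Jb$ to within $\theta/2$. If the result is at least $7\theta/2$, keep $I\times J$. Then $a+b\ge3\theta$, so $\max(2L,r/2)\le a+b-\theta\le r$ and the rectangle is far.
\item Otherwise subdivide the cube. In this case it contains a point of $X\times Y$ at which $r\le5\theta$.
\end{enumerate}

We claim that only $O(h^{-d})$ cubes of side $h$ are subdivided. Take two points $(x,y)$ and $(x',y')$ of $X\times Y$ with $r\le5\theta$, lying in the same cube of side $h_0$. Put $u=x-x'$ and $v=y-y'$. The potentials cancel in the cross-difference and $r\ge0$, so
\[
\kappa(x,y;x',y')=\eps\big(r(x,y)+r(x',y')-r(x,y')-r(x',y)\big)\le10Mh^2.
\]
On the other hand $\kappa(x,y;x',y')$ is an average of $\bracket{u,D^2_{xy}c\,v}$ over points of that cube. By~\eqref{eq:hessian},
\[
\kappa(x,y;x',y')\ge-\bracket{u,Bv}-\tfrac12\abs u\abs{Bv}\ge\tfrac14\big(\abs u^2+\abs{Bv}^2\big)-\tfrac12\abs{u+Bv}^2.
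\]
Hence, if $x+By$ and $x'+By'$ lie in a common cube of side $h$ in $\R^d$, the two points are at distance $O(h)$. The range of $x+By$ is covered by $O(h^{-d})$ such cubes, and there are $O(1)$ cubes of side $h_0$. The claim follows.

Thus $O(h^{-d})$ cubes of side $h$ are examined, and each gives a rectangle of size $O(\Lambda(1+Nh^d))$. By rule (a) there are $O(\ln N)$ levels, all with $h^{-d}=O(N)$. The examined rectangles therefore have total size $O(\Lambda N\ln N)$, and rule (a) produces $O(\Lambda^2N)$ entries. The work is proportional to these sizes, up to a factor $(\ln N)^{O(1)}$.
\end{proof}

For arbitrary points this count fails. We use instead that for the quadratic cost $r$ is a nonnegative matrix of bounded rank.

\begin{lemma}\label{lemma:rank}
For the quadratic cost, and for short potentials with $r\ge0$, a good partition of size $N^{\alpha_d+o(1)}$ can be computed in time $N^{\alpha_d+o(1)}$.
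\end{lemma}
\begin{proof}
Put $k=d+2$ and $j=\lfloor(k-1)/2\rfloor=\lceil d/2\rceil$, so that $\alpha_d=2j/(j+1)\ge1$. We have $r(x,y)=\bracket{U_x,W_y}$ for the nonzero vectors of $\R^k$
\[
U_x=\Big(x,\ 1,\ \frac{\abs x^2}{2\eps}+\psi(x)\Big),\qquad W_y=\Big(-\frac y\eps,\ \frac{\abs y^2}{2\eps}-\phi(y),\ 1\Big).
\]
We first partition $X\times Y$ into rectangles on which
\begin{equation}\label{eq:nonnegative}
r(x,y)=\sum_{i=1}^k\lambda_i(x)\,h_i(y),\qquad\lambda_i\ge0,\quad h_i\ge0.
\end{equation}

\emph{Step 1: one cut.} Let $t=2^{\lceil\sqrt{\ln N}\rceil}$ and $s=\lceil Ct\ln N\rceil$. Given a rectangle $I\times J$, draw $s$ columns from $J$ uniformly and independently. For each closed orthant $O$ of $\R^k$ consider the polytope
\[
\{U\in O:\ \norm U_1=1,\ \bracket{U,W_y}\ge0\text{ for every sampled }y\}.
\]
Since $r\ge0$, these polytopes cover the points $U_x/\norm{U_x}_1$. Each has dimension at most $k-1$ and at most $s+k$ facets. By the upper bound theorem, its bottom-vertex triangulation has $O(s^j)$ simplices, see~\cite{clarkson}. This triangulation uses no new vertices and is found in $s^{O(1)}$ operations. Assign each row $x\in I$ to one simplex containing $U_x/\norm{U_x}_1$.

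Say that a column $y$ \emph{conflicts} with a simplex if $\bracket{z,W_y}<0$ at one of its vertices $z$. Every vertex is determined by an orthant and $k-1$ constraints, so it belongs to a list of $N^{O(1)}$ candidates that does not depend on the sample. A candidate with $\bracket{z,W_y}<0$ for more than $\abs J/(kt)$ columns satisfies all the sampled constraints with probability at most $e^{-s/(kt)}$. For large $C$, with probability at least $1-N^{-10}$, each simplex therefore conflicts with at most $\abs J/t$ columns.

The rows assigned to a simplex with vertices $z_i$ satisfy $U_x=\sum_i\lambda_i(x)z_i$ with $\lambda_i(x)\ge0$. Together with the columns that do not conflict with it, they form a rectangle of the form~\eqref{eq:nonnegative}, with $h_i(y)=\bracket{z_i,W_y}$. To treat the conflicting columns, split these rows into groups of at most $\lceil\abs I/t^j\rceil$. What remains of $I\times J$ is then at most $\Theta t^j$ rectangles, where $\Theta=(\ln N)^{O(1)}$. Each has at most $\lceil\abs I/t^j\rceil$ rows and $\abs J/t$ columns.

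\emph{Step 2: recursion.} Suppose that both sides of a rectangle are at most $n$. If $n<t^{j+1}$, split it into single entries. Otherwise apply Step 1, and apply it again to each remaining rectangle with the roles of rows and columns exchanged. The time spent and the size of the finished rectangles are $nt^{O(1)}$. At most $\Theta^2t^{2j}$ rectangles remain, with sides at most $2n/t^{j+1}$.

At depth $i$ the bound on the sides is $n_i=N(2/t^{j+1})^i\ge1$, and $t^{2ji}=(2^iN/n_i)^{\alpha_d}$. The total time and size at this depth are at most
\[
\Theta^{2i}\,t^{2ji}\,n_i\,t^{O(1)}\le(4\Theta^2)^i\,t^{O(1)}N^{\alpha_d}=N^{\alpha_d+o(1)},
\]
because $i=O(\sqrt{\ln N})$. By a union bound all the cuts succeed with high probability.

\emph{Step 3: far and smooth rectangles.} Each number $\lambda_i(x)$ or $h_i(y)$ is obtained from the vectors $U,W$ by $O(1)$ arithmetic operations, so it is short. The rows of a rectangle~\eqref{eq:nonnegative} thus fall into $(\ln N)^{O(1)}$ classes, on each of which $t_i\le\lambda_i\le2t_i$ for all $i$, with $t_i$ equal to zero or to a power of $2$. Fix a class and write $\lambda_i(x)=t_i(\frac32+\xi_i(x))$ with $\abs{\xi_i}\le\frac12$. Put $b(y)=\sum_it_ih_i(y)$, so that $b\le r\le2b$.

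The columns with $b(y)\ge2L$ form a far rectangle with this class. For the other columns, $r(x,y)=g_y(\xi(x))$ with $g_y(\xi)=\sum_it_ih_i(y)(\frac32+\xi_i)$. On the unit polydisc $\abs{g_y}\le\frac52b(y)\le5L$, so they form a smooth rectangle.
\end{proof}

We can now finish the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{thm:eot}(ii) and (iii)]
Let $C_0$ be an integer bound for $\abs c$. Start from $\phi=0$ and $\psi=\lceil C_0/\eps+2\ln N\rceil$. This pair is admissible, and its error $G_0=H(\pi^*|\pi)$ is $O(1/\eps+\ln N)$. Repeat the following round.
\begin{enumerate}[1.]
\item Compute a good partition by Lemma~\ref{lemma:dyadic} or Lemma~\ref{lemma:rank}, and from it the matrix $K=A_1A_2$ of Lemma~\ref{lemma:model}.
\item Compute a $\tau$-solution for $K$ by Theorem~\ref{thm:product} with $\ell=2$, and add it to $(\phi,\psi)$. The theorem applies because $K$ is positive.
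\item Shift $\phi$ and $\psi$ by a common constant so that $\psi$ vanishes at a fixed point of $X$. Round $\phi$ down and $\psi$ up to multiples of $\tau$.
\end{enumerate}
The last step preserves admissibility and increases the error by at most $2\tau$. By Lemma~\ref{lemma:outer} the errors satisfy $G_{n+1}\le\frac34G_n+6\tau N^2$. Hence
\[
G_n\le(3/4)^nG_0+\delta/4,
\]
and $O(\ln(N/(\eps\delta)))$ rounds give a $\delta$-solution.

It remains to check that the potentials stay short, uniformly in $n$. By~\eqref{eq:gap},
\[
\bracket{r,\mu\otimes\nu}=\bracket{c/\eps,\mu\otimes\nu}-H^*(R)+G_n=O(1/\eps+\ln N).
\]
Since $r\ge0$, each entry of $r$ is at most this quantity divided by $\min\mu\cdot\min\nu$. With the normalization of $\psi$, this bounds both potentials by a fixed short number, and they are multiples of $\tau$. Each round therefore takes time $\Lambda^2N^{1+o(1)}$ in case (ii), where we may assume $\Lambda\le N$, and $N^{\alpha_d+o(1)}$ in case (iii).
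\end{proof}

\subsubsection*{Discussion on the running time}
Although $\pi^*$ is dense, the solution can be used as quickly as it is computed. In case (i) the scaled matrix $\widetilde R$, and in the other cases the matrix $K$ built from the final potentials, is a sparse nonnegative product within $O(\sqrt\delta)$ of $\pi^*$ in $\norm{\cdot}_1$. Through its factors one can apply the plan to a vector or sample from it.

For arbitrary points in dimension $d\ge3$ and very small $\eps$ we do not reach almost-linear time. In that regime a single Sinkhorn step already gives the distance from each $x$ to $Y$, because $-\eps\ln\sum_yR(x,y)$ is within $\eps\ln N$ of $\min_yc(x,y)$. The exponent $\alpha_d$ is that of the best algorithm we know for the closest pair between two sets in $\R^d$~\cite{aesw}. This is a comparison, and we prove no lower bound.

Our bounds are asymptotic. The factor $N^{o(1)}$ contains that of~\cite{ckl}, as well as powers of $\ln N$ that grow with $d$, and we make no claim about practical speed.

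\begin{example}[Images and samples]
Take the quadratic cost, or more generally $c(x,y)=h(x-y)$ with $h$ analytic and $D^2h$ invertible. Two histograms on a regular grid of $N$ cells satisfy the assumption of Theorem~\ref{thm:eot}(ii) with $\Lambda=O(1)$, whatever their weights and supports. For $N$ independent samples from each of two bounded densities on $[0,1)^d$, rounded to short precision, a Chernoff bound gives $\Lambda=O(\ln N)$ with high probability. In both cases~\eqref{eq:eot} is solved in time $N^{1+o(1)}$.

For instance, consider two planar images and the quadratic cost with $\eps=1/N$, which corresponds to a blur of about one pixel. A marginal error $\delta$ in relative entropy is guaranteed by~\cite{leger} after $O(N/\delta)$ Sinkhorn steps. This takes time of order at least $N^2/\delta$, however fast each step is made. The algorithm of~\cite{ckl} applied to the full matrix takes time $N^{2+o(1)}$. Theorem~\ref{thm:eot} gives a $\delta$-solution in time $N^{1+o(1)}$, even for $\delta=N^{-100}$.
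\end{example}

\end{document}
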